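\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\lp}{\langle}
\newcommand{\rp}{\rangle}
\newcommand{\qed}{\hspace*{\fill}\rule{3mm}{3mm}\par\medskip}
\newcommand{\Pf}{\noindent{\bf Proof:} }
\newcommand{\Rk}{\medskip\noindent{\bf Remark} }

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{Ex}[theo]{Example}
\newtheorem{ques}[theo]{Question}

\begin{document}

\title{Waist Comparison for the Bakry-Emery Ricci Tensor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By Gromov's waist inequality, every continuous map from a round sphere or a Gaussian space to $\R^k$ has a fiber with large neighborhoods. We show that a positive lower bound on the Bakry-Emery Ricci tensor implies such an inequality, with constants independent of the dimension, exactly when $k\le 2$. For maps to the plane it is enough to have $\Ric_f\ge 0$ and a spectral gap, with no condition on $f$. For $k\ge 3$ the inequality fails with any constants, even for closed Riemannian manifolds with $\Ric\ge 1$. It follows that spaces with $\Ric_f\ge 1$ are not uniformly Lipschitz images of Gaussian spaces, already in dimension four.
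\end{abstract}

\section{Introduction}

Let $(M^n,g,e^{-f}dvol_g)$ be a smooth metric measure space with $M$ compact and connected, and let
\[ \Ric_f=\Ric+\Hess f \]
be its Bakry-Emery Ricci tensor \cite{BE}. We write $\mu$ for the weighted measure normalized to have mass one, and $N_r(A)$ for the closed $r$-neighborhood of a set $A$. The first positive eigenvalue of $-\Delta_f=-\Delta+\nabla f\cdot\nabla$ is denoted by $\lambda_1$. If $M$ has a boundary we use the Neumann condition.

Wei and Wylie \cite{WW} extended the main comparison theorems for Ricci curvature to $\Ric_f$. Their results require control of $f$ or of its radial derivative, and their examples show that this control is needed. The isoperimetric comparison is different, since it depends on neither $f$ nor $n$. Bakry and Ledoux \cite{BL} proved that if $M$ is closed and $\Ric_f\ge\lambda>0$, then
\begin{equation}\label{BL}
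\mu(N_r(A))\ge \Phi\big(\Phi^{-1}(\mu(A))+\sqrt\lambda\, r\big),
\end{equation}
where $\Phi$ is the standard normal distribution function. In particular, the median level set of any continuous function has neighborhoods at least as large as those of a hyperplane through the origin in the Gaussian model.

In the model spaces Gromov \cite{Gr} found the analogue in every codimension. Let $\gamma_N$ be the standard Gaussian measure on $\R^N$ and let $k\le N$. His theorem states that for each continuous $F:\R^N\to\R^k$ there is $y$ with
\begin{equation}\label{Gromov}
\gamma_N\big(N_r(F^{-1}(y))\big)\ge\gamma_k(B(0,r))\qquad\mbox{for all } r>0.
\end{equation}
On the round sphere the same holds with a great subsphere of codimension $k$ as the model fiber. See also \cite{Me,Kl}. The proof cuts the space into convex pieces that are almost $k$-dimensional, and Ricci curvature gives no control of such pieces when $k\ge2$. So one is led to ask whether the waist inequality is a comparison theorem for Ricci curvature, as it is for $k=1$. We know of no earlier answer for $2\le k<n$.

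We answer the dimension-free form of this question for every $k$. The answer is yes for $k=2$.

\begin{theo}[Waist Comparison.]\label{waist}
There are universal constants $c,C>0$ with the following property. Suppose that $\partial M$ is empty or convex and that $\Ric_f\ge-\lambda_1/500$. Then every continuous map $F:M\to\R^2$ has a fiber $Z=F^{-1}(y)$ such that

a) $\mu(N_r(Z))\ge c\,(\sqrt{\lambda_1}\,r)^5$ for $0<r\le1/\sqrt{\lambda_1}$;

b) $\mu(M\setminus N_r(Z))\le 2e^{-c\sqrt{\lambda_1}\,r}$ for all $r>0$;

c) if $M$ is closed and $\Ric_f\ge\lambda>0$, then $\mu(N_r(Z))\ge\Phi(\sqrt\lambda\,r-C)$ for $r\ge1/\sqrt\lambda$.
\end{theo}

For $k\ge3$ the answer is no. Every nonempty fiber contains a point, so its $r$-neighborhood contains a ball of radius $r$. The next theorem shows that essentially nothing more can be said.

\begin{theo}[Failure in Codimension Three.]\label{failure}
Let $M^n$ be closed, with $n\ge4$ and $\Ric_f>\lambda g$ for some $\lambda\in\R$. Given $\delta,R>0$, there are a smooth pair $(\tilde g,\tilde f)$ on $M$ with $\Ric_{\tilde f}>\lambda\tilde g$ and a continuous map $F:M\to\R^3$ such that
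\begin{equation}\label{small}
\tilde\mu\big(\tilde N_r(F^{-1}(y))\big)\le 3\sup_{x\in M}\mu(B(x,r+\delta))+\delta
\end{equation}
for all $y\in\R^3$ and $0<r\le R$. The left side is computed with $(\tilde g,\tilde f)$ and the right side with $(g,f)$.
\end{theo}

\Rk\textbf{1} Part b) of Theorem \ref{waist} extends to planar maps the theorem of Gromov and V.~Milman \cite{GM} that a spectral gap gives exponential concentration. Their theorem needs no curvature bound, but ours does (Example \ref{expander}). It applies in particular to smooth convex bodies in $\R^n$ with log-concave densities.

\Rk\textbf{2} Part c) is optimal up to the additive constant $C$. We do not prove the sharp inequality for $k=2$, and we do not expect the exponent $5$ in part a) to be the best one. The model exponent is $2$.

\Rk\textbf{3} Composing $F$ with an inclusion $\R^3\subset\R^k$ gives Theorem \ref{failure} for every $k\ge3$.

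\medskip
We single out two consequences of Theorem \ref{failure}. The first shows that the failure is not caused by the weight.

\begin{coro}\label{riem}
Let $\varepsilon,R>0$. In every sufficiently large dimension there are a closed Riemannian manifold $X$ with $\Ric\ge1$ and a continuous map $F:X\to\R^3$ such that
\[ \vol\big(N_R(F^{-1}(y))\big)\le\varepsilon\,\vol(X)\qquad\mbox{for all } y. \]
In particular, for each $k\ge3$ Gromov's waist inequality for the sphere does not extend to manifolds with the same lower Ricci curvature bound.
\end{coro}

The second concerns transport. Caffarelli \cite{Ca} showed that a probability measure $e^{-f}dx$ on Euclidean space with $\Hess f\ge1$ is a $1$-Lipschitz image of the Gaussian measure. E.~Milman \cite{M3} proposed Riemannian versions of this theorem. Lipschitz maps from Gaussian spaces of larger dimension were studied in \cite{MS}. A lower bound on $\Ric_f$ yields no such map, whatever the Lipschitz constant and the dimension of the source.

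\begin{coro}\label{transport}
For every $n\ge4$ and $L>0$ there is a smooth pair $(g,f)$ on $S^n$ with $\Ric_f\ge g$ such that, for all $N$, no $L$-Lipschitz map $\R^N\to(S^n,g)$ pushes $\gamma_N$ forward to $\mu$.
\end{coro}

To prove Theorem \ref{waist} we study functions that change sign when continued around a fiber. These are the half-flux Aharonov-Bohm wave functions of \cite{HHOO}, and we use the familiar principle that a simple eigenfunction cannot change sign around a contractible loop of operators. The new step is a Bochner estimate which confines the lowest eigenvalue as long as the fiber has small neighborhoods. A related phenomenon was found by Bader and Sauer \cite{BS}, who derived codimension two waist inequalities for the finite covers of a fixed manifold from property (T).

To prove Theorem \ref{failure} we push a fine grid of codimension three far away from almost all of the measure. Local changes of the metric that are paid for by a weight or a collapsed fiber go back to Sha-Yang \cite{SY} and Anderson \cite{An}. See \cite{HNW,RT} for later developments, and \cite{UW}, where surgeries over the centers of small cells are used to study Urysohn width. The conformal change we use is the one behind the Majumdar-Papapetrou metrics. Collapsing the complement of a skeleton onto the dual skeleton is a standard device in the theory of widths.

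Section \ref{twisted} contains the Bochner estimate and Section \ref{waist-sec} the proof of Theorem \ref{waist}. Section \ref{appl} applies it to spaces with $\Ric_f\ge0$. The local construction is carried out in Section \ref{stretch-sec}, and Theorem \ref{failure} and its corollaries are proved in Section \ref{failure-sec}. Examples and questions are collected in Section \ref{examples}. Appendix \ref{lott} recalls how to pass from $\Ric_f$ to $\Ric$.

\section{A Bochner Estimate for Twisted Functions}\label{twisted}

Throughout this section $\partial M$ is empty or convex, and the metric is scaled so that $\lambda_1=1$. Integrals are taken with respect to $\mu$. Thus
\begin{equation}\label{poincare}
\Var(\varphi)=\int\varphi^2-\Big(\int\varphi\Big)^2\le\int|\nabla\varphi|^2\qquad\mbox{for }\varphi\in H^1(M).
\end{equation}
We put $\kappa=1/500$.

Let $\Omega\subset M$ be nonempty and open, and let $\hat\Omega\to\Omega$ be a two-sheeted covering, possibly disconnected. A \emph{twisted function} is a real function on $\hat\Omega$ that is odd under the deck involution. If $u$ and $v$ are twisted, then $uv$, $|u|$, $|\nabla u|$ and $|\Hess\,u|$ descend to $\Omega$, and we extend them to $M$ by zero. By the support of $u$ we mean that of $|u|$. Write
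\[ \lp u,v\rp=\int uv,\qquad Q(u)=\frac{\int|\nabla u|^2}{\int u^2}. \]

Let $H$ be the $H^1$-closure of the Lipschitz twisted functions with compact support in $\Omega$. For $u\in H$ we have $|u|\in H^1(M)$ and $|\nabla|u||=|\nabla u|$ almost everywhere. By the Sobolev inequality on $M$, bounded subsets of $H$ are bounded in $L^p$ for some $p>2$. Together with Rellich's theorem on compact subsets of $\Omega$, this shows that $H$ embeds compactly in $L^2$. So $Q$ has eigenvalues $\nu_1\le\nu_2\le\cdots$.

An eigenfunction $u$ with eigenvalue $\nu$ satisfies
\begin{equation}\label{weak}
\int\lp\nabla u,\nabla v\rp=\nu\int uv\qquad\mbox{for all } v\in H.
\end{equation}
It is smooth on $\hat\Omega$, solves $\Delta_fu=-\nu u$, and has zero normal derivative along $\partial M\cap\Omega$. Moser iteration shows that it is bounded. Hence we may take $v=\xi\psi(u)$ in (\ref{weak}), for any Lipschitz function $\xi$ on $M$ and any odd, locally Lipschitz $\psi$.

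The first lemma uses no curvature assumption.

\begin{lemma}\label{simple}
We have $\nu_2>1/8$. Consequently, if the set $\{u\in H\setminus\{0\}:Q(u)<\kappa\}$ is nonempty, the relation $\lp u,v\rp>0$ divides it into exactly two equivalence classes, which are exchanged by $u\mapsto-u$.
\end{lemma}

\Pf Suppose $Q\le1/8$ on the span of two $L^2$-orthonormal elements $u,v$. If $w$ is a unit vector in this span, then (\ref{poincare}) gives $\Var|w|\le1/8$, and so $(\int|w|)^2\ge7/8$. For any two such unit vectors it follows that
\[ \int|w||w'|\ge\int|w|\int|w'|-\sqrt{\Var|w|\,\Var|w'|}\ge\frac34. \]
Apply this to the pair $u,v$ and to the pair $(u\pm v)/\sqrt2$. We get
\[ \int\big(2|uv|+|u^2-v^2|\big)\ge3. \]
But $(2uv)^2+(u^2-v^2)^2=(u^2+v^2)^2$, so the integrand is at most $\sqrt2(u^2+v^2)$. The integral is then at most $2\sqrt2<3$, a contradiction.

Now let $\varphi$ be a unit first eigenfunction. A unit vector $u$ with $Q(u)<\kappa$ satisfies $1-\lp u,\varphi\rp^2<8\kappa<1/2$. So it makes an angle less than $\pi/4$ with exactly one of $\pm\varphi$, and this determines its class. \qed

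The next lemma is the key estimate. If the twisting takes place in a set with small neighborhoods, a small first eigenvalue must in fact be much smaller.

\begin{lemma}\label{gap}
There is a universal $\varepsilon_0\in(0,1/4)$ with the following property. Assume $\Ric_f\ge-\kappa$. Let $0<r\le1$, and let $Z\subset M$ be closed, with
\[ M\setminus Z\subset\Omega\qquad\mbox{and}\qquad\mu(N_r(Z))\le\varepsilon_0r^5. \]
If $\nu_1\le\kappa$, then there is a Lipschitz twisted function $v\ne0$, with compact support in $M\setminus Z$, such that $Q(v)\le\kappa/2$.
\end{lemma}

\Pf Let $u$ be a first eigenfunction with $\int u^2=1$. Write $\nu=\nu_1$, $N_s=N_s(Z)$ and $\varepsilon=\varepsilon_0^{7/8}$.

\medskip\noindent\textbf{Step 1: $u$ has little energy near $Z$.}
Take $v=|u|^{2q-2}u$ in (\ref{weak}) and apply (\ref{poincare}) to $|u|^q$. For $q=2,4,8$ this gives
\[ \int|u|^{2q}-\Big(\int|u|^q\Big)^2\le\frac{q^2\nu}{2q-1}\int|u|^{2q}\le\frac12\int|u|^{2q}. \]
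Therefore $\int u^4\le2$, $\int u^8\le8$ and $\int u^{16}\le128$. By H\"older's inequality,
\begin{equation}\label{mass}
\int_{N_r}u^2\le2(\varepsilon_0r^5)^{7/8}\le2\varepsilon r^4.
\end{equation}
Let $\xi$ be a cutoff function that equals $1$ on $N_{r/2}$, vanishes outside $N_r$, and has $|\nabla\xi|\le2/r$. Taking $v=\xi^2u$ in (\ref{weak}) we obtain
\begin{equation}\label{energy}
\int_{N_{r/2}}|\nabla u|^2\le2\nu\int\xi^2u^2+4\int u^2|\nabla\xi|^2\le34\,\varepsilon r^2.
\end{equation}

\medskip\noindent\textbf{Step 2: $|\nabla u|$ is almost constant.}
Let $\eta$ be a cutoff function that vanishes on $N_{r/4}$, equals $1$ outside $N_{r/2}$, and has $|\nabla\eta|\le4/r$. Its support is a compact subset of $M\setminus Z$. By (\ref{energy}),
\[ E:=\int|\nabla\eta|^2|\nabla u|^2\le544\,\varepsilon. \]
The weighted Bochner formula is local, so it applies to $u$:
\[ \tfrac12\Delta_f|\nabla u|^2=|\Hess\,u|^2+\lp\nabla u,\nabla\Delta_fu\rp+\Ric_f(\nabla u,\nabla u)\ge|\Hess\,u|^2-2\kappa|\nabla u|^2. \]
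Multiply by $\eta^2$ and integrate by parts. The outward derivative of $|\nabla u|^2$ along $\partial M$ is nonpositive, by convexity and the Neumann condition. Hence
\[ \int\eta^2|\Hess\,u|^2\le2\kappa\nu+2\int\eta|\nabla\eta||\nabla u||\Hess\,u|\le2\kappa\nu+\frac12\int\eta^2|\Hess\,u|^2+2E. \]
The function $G=\eta|\nabla u|$ is Lipschitz on $M$. By (\ref{poincare}),
\begin{equation}\label{var}
\Var(G)\le2\int\eta^2|\Hess\,u|^2+2E\le8\kappa\nu+10E.
\end{equation}

\medskip\noindent\textbf{Step 3: a fixed part of the energy lies in a small set.}
Let $S=\{x\in M:|u|(x)<1/2\}$. Since $\Var|u|\le\nu$ and $\int|u|\ge\sqrt{1-\nu}>0.99$, Chebyshev's inequality gives $\mu(S)\le5\nu\le5\kappa$. Take $v=\psi(u)$ in (\ref{weak}), where $\psi(t)=\max\{-1/2,\min\{t,1/2\}\}$. Then
\[ \int_S|\nabla u|^2=\nu\int u\,\psi(u)\ge\frac\nu4\,(1-\mu(S))\ge\frac\nu5. \]
On the other hand, (\ref{energy}), (\ref{var}) and the bound $(\int G)^2\le\nu$ give
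\begin{align*}
\int_S|\nabla u|^2&\le\int_SG^2+34\varepsilon\le2\mu(S)\Big(\int G\Big)^2+2\Var(G)+34\varepsilon\\
&\le26\kappa\nu+20E+34\varepsilon.
\end{align*}
As $26\kappa<1/10$, we conclude that $\nu\le200E+340\varepsilon\le C\varepsilon$ with $C$ universal.

Finally put $v=\eta u$. By (\ref{mass}) we have $\int v^2\ge1-2\varepsilon$ and $\int|\nabla v|^2\le2\nu+64\varepsilon$. So $Q(v)\le\kappa/2$ if $\varepsilon_0$ is small enough. \qed

\section{Waist Comparison}\label{waist-sec}

\noindent\textbf{Proof of Theorem \ref{waist}}: All statements are invariant under scaling, so assume $\lambda_1=1$. Identify $\R^2$ with $\C$. For $y\in\C$ consider the double covering
\[ \hat\Omega_y=\{(x,w)\in\Omega_y\times\C:w^2=F(x)-y\}\longrightarrow\Omega_y=M\setminus F^{-1}(y). \]
It inherits a smooth structure and a metric from $M$, although $F$ is only continuous. Let $\mathcal U_y$ be the set of nonzero Lipschitz twisted functions for this covering that have compact support in $\Omega_y$ and satisfy $Q<\kappa$. Put
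\[ \mathcal G=\{y\in\C:\mathcal U_y\ne\emptyset\}. \]
We will show that any boundary point of $\mathcal G$ gives the required fiber.

We first explain how to move a twisted function from one value of $y$ to another. Let $u$ be a twisted function with compact support in $\Omega_y$. Let $D_u$ be the open disc with center $y$ and radius $\min_{\mathrm{supp}\,u}|F-y|$. For $y'\in D_u$ the map
\[ (x,w)\longmapsto\Big(x,\ w\sqrt{1+\frac{y-y'}{F(x)-y}}\,\Big), \]
with the principal square root, identifies $\hat\Omega_y$ with $\hat\Omega_{y'}$ over a neighborhood of $\mathrm{supp}\,u$. It carries $u$ to a twisted function $u^{y'}$ with the same $|u|$ and $|\nabla u|$. In particular $\mathcal G$ is open.

Let $v$ be a second such function, possibly based at another point. For fixed $x$, the real number $(u^{y'}v^{y'})(x)$ is continuous in $y'$ and has constant absolute value. Hence
\begin{equation}\label{const}
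\lp u^{y'},v^{y'}\rp\ \mbox{ is constant on the convex set }D_u\cap D_v.
\end{equation}

By Lemma \ref{simple}, for $y\in\mathcal G$ the set $\mathcal U_y$ consists of two classes. Let $\mathcal E$ be the set of pairs formed by a point $y\in\mathcal G$ and one of its two classes. Each $u\in\mathcal U_y$ labels the two classes over $D_u$ as those of $u^{y'}$ and $-u^{y'}$. By (\ref{const}), two such labelings differ by a constant sign where both are defined. So $\mathcal E\to\mathcal G$ is a two-sheeted covering.

Suppose $|y|>\max|F|$, so that $\Omega_y=M$. Let $\zeta^2=-y$. On $\hat\Omega_y$ the number $(w/\zeta)^2=1-F(x)/y$ has positive real part. Therefore
\[ u_\zeta(x,w)=\mathrm{sign}\,\mathrm{Re}(w/\zeta) \]
is a locally constant twisted function, and it lies in $\mathcal U_y$. We have $u_{-\zeta}=-u_\zeta$. For $y'$ near $y$ we also have $u_\zeta^{y'}=u_{\zeta'}$, where $\zeta'$ is the square root of $-y'$ near $\zeta$. Thus $\mathcal G$ contains a large circle, and over it $\mathcal E$ is the connected covering $\zeta^2=-y$. Since $\C$ is simply connected, $\mathcal G\ne\C$.

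Choose $y\in\partial\mathcal G$ and put $Z=F^{-1}(y)$. As $\mathcal G$ is open, $y\notin\mathcal G$.

\medskip\noindent\textbf{Proof of Part a).}
Suppose that $\mu(N_r(Z))<\varepsilon_0r^5$ for some $r\le1$. The compact sets $Z_\sigma=\{|F-y|\le\sigma\}$ decrease to $Z$ as $\sigma\to0$, so $N_r(Z_\sigma)$ decreases to $N_r(Z)$. Fix $\sigma>0$ with $\mu(N_r(Z_\sigma))\le\varepsilon_0r^5$, and pick $y'\in\mathcal G$ with $|y'-y|<\sigma/2$.

Then $M\setminus Z_\sigma\subset\Omega_{y'}$, and the first eigenvalue for $\hat\Omega_{y'}$ is less than $\kappa$. Lemma \ref{gap} gives $v\in\mathcal U_{y'}$ supported in $M\setminus Z_\sigma$. On that set $|F-y'|>\sigma/2$, so $y\in D_v$. Hence $v^y\in\mathcal U_y$, which contradicts $y\notin\mathcal G$.

\medskip\noindent\textbf{Proof of Part b).}
This is now the argument of \cite{GM}. For integers $j\ge1$ let $b_j=1-\mu(N_j(Z))$, and let $\varphi=\min\{d(\cdot,N_j(Z)),1\}$. It vanishes on a set of measure at least $\varepsilon_0$ and equals $1$ on a set of measure at least $b_{j+1}$. Therefore
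\[ \varepsilon_0b_{j+1}\le\Var(\varphi)\le\int|\nabla\varphi|^2\le b_j-b_{j+1}. \]
So $b_j\le(1+\varepsilon_0)^{1-j}$, and part b) follows with $c=\log(1+\varepsilon_0)$.

\medskip\noindent\textbf{Proof of Part c).}
The Bochner formula gives $\lambda\le\lambda_1=1$. So $A=N_{1/\sqrt\lambda}(Z)$ has measure at least $\varepsilon_0$. Apply (\ref{BL}) to $A$ and take $C=1-\Phi^{-1}(\varepsilon_0)$. \qed

\section{Applications of the waist comparison.}\label{appl}

Let $w_k(M)$ be the infimum of all $r$ such that every continuous map $M\to\R^k$ has a fiber $Z$ with $\mu(N_r(Z))\ge3/4$. These numbers increase with $k$. The first one measures concentration in the usual sense. Under nonnegative curvature the second one is no larger, up to a universal factor.

\begin{coro}\label{equiv}
If $\Ric_f\ge0$ and $\partial M$ is empty or convex, then
\[ \frac c{\sqrt{\lambda_1}}\le w_1(M)\le w_2(M)\le\frac C{\sqrt{\lambda_1}} \]
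with universal constants $c,C>0$.
\end{coro}

\Pf The last inequality follows from Theorem \ref{waist} b). For the first we use a theorem of E.~Milman \cite{M1,M2}: under the present hypotheses, if $\mu(N_s(A))\ge3/4$ whenever $\mu(A)\ge1/2$, then $\lambda_1\ge c/s^2$.

Let $r>w_1(M)$ and $\mu(A)\ge1/2$. Some level set $\{d(\cdot,A)=y\}$ has an $r$-neighborhood of measure at least $3/4$. This neighborhood meets $A$, so $y\le r$, and the neighborhood lies in $N_{2r}(A)$. Hence Milman's theorem applies with $s=2r$. \qed

So any lower bound for the spectral gap of a convex body or of a manifold with $\Ric\ge0$ is also a waist inequality for maps to the plane, with only a universal loss. In contrast, Corollary \ref{riem} shows that $w_3$ is unbounded on the class of closed manifolds with $\Ric\ge1$.

\section{Stretching Along Submanifolds of Codimension Three}\label{stretch-sec}

In this section we show that a submanifold of codimension three can be pushed arbitrarily far away, at almost no cost in measure and with no loss in the curvature bound. We write $\vol_f$ for the weighted volume before normalization.

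\begin{prop}\label{stretch}
Let $M^n$ be closed, with $\Ric_f>\lambda g$. Let $\Sigma\subset M$ be a closed submanifold of codimension three with trivial normal bundle, and let $U$ be an open neighborhood of $\Sigma$. Given $\varepsilon\in(0,1)$ and $R>0$, there is a smooth pair $(\tilde g,\tilde f)$, equal to $(g,f)$ outside $U$, such that
\begin{enumerate}
\item $\Ric_{\tilde f}>\lambda\tilde g$;
\item $\tilde g\ge(1-\varepsilon)^2g$;
\item $\vol_{\tilde f}(U)\le\vol_f(U)+\varepsilon$;
\item $d_{\tilde g}(\Sigma,M\setminus U)\ge R$.
\end{enumerate}
\end{prop}

We need two curvature formulas. The usual formulas for the Ricci tensor and the Hessian under a conformal change show that the pair $\hat g=e^{2u}g$, $\hat f=f+(n-2)u$ has
\begin{equation}\label{conformal}
\Ric_{\hat f}=\Ric_f-(\Delta_fu)\,g-(n-2)\,du\otimes du-du\otimes df-df\otimes du.
\end{equation}
The weight is chosen so that $\Hess\,u$ cancels. The second formula is contained in the proof of the next lemma. From now on $d=n-3$, and $D$ and $\Delta_0$ are the Euclidean gradient and Laplacian in the variable $z\in\R^3$.

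\begin{lemma}\label{warped}
Let $(\Sigma^d,g_\Sigma)$ be closed, and let $f_\Sigma\in C^\infty(\Sigma)$ and $\lambda\in\R$. There is $C_0\ge0$ with the following property. If $a(z),b(z)\ge0$ satisfy
\begin{equation}\label{ab}
-\Delta_0b-|Db|^2-(d+1)|Da|^2>C_0e^{2b},\qquad-\Delta_0a>C_0e^{2b},
\end{equation}
then the pair
\begin{equation}\label{pair}
\tilde g=e^{2a}g_\Sigma+e^{2b}dz^2,\qquad\tilde f=f_\Sigma+d\cdot a+b
\end{equation}
has $\Ric_{\tilde f}>\lambda\tilde g$.
\end{lemma}

\Pf Let $X\in\R^3$ and $Y\in T\Sigma$, with norms taken in $dz^2$ and $g_\Sigma$. Use the curvature formulas for a warped product over the base $e^{2b}dz^2$, and apply (\ref{conformal}) in dimension three to that base. The result is
\begin{align*}
\Ric_{\tilde f}(X,X)&=-(\Delta_0b)|X|^2-(Xb)^2-d\,(Xa)^2,\\
\Ric_{\tilde f}(Y,Y)&=\Ric^\Sigma_{f_\Sigma}(Y,Y)-e^{2a-2b}(\Delta_0a)|Y|^2,\\
\Ric_{\tilde f}(X,Y)&=-(Xa)(Yf_\Sigma).
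\end{align*}
Choose $C_\Sigma\ge0$ with $\Ric^\Sigma_{f_\Sigma}-df_\Sigma\otimes df_\Sigma\ge-C_\Sigma g_\Sigma$. Since $2|Xa||Yf_\Sigma|\le(Xa)^2+(Yf_\Sigma)^2$, the inequalities (\ref{ab}) give
\[ \Ric_{\tilde f}(X+Y,X+Y)>C_0e^{2b}|X|^2+(C_0e^{2a}-C_\Sigma)|Y|^2 \]
whenever $X+Y\ne0$. As $a\ge0$, we may take $C_0=|\lambda|+C_\Sigma$. \qed

We will also use the identity
\begin{equation}\label{power}
-\Delta_0(|z|^2+\tau^2)^{-p/2}=p\,(|z|^2+\tau^2)^{-p/2-2}\big((1-p)|z|^2+3\tau^2\big).
\end{equation}
Its right side is positive for $0<p<1$. This is where codimension three is needed.

\medskip\noindent\textbf{Proof of Proposition \ref{stretch}}:
Choose an orthonormal frame of the normal bundle, and use the normal exponential map to identify a tube in $U$ with $\Sigma\times\{|z|<r_0\}$. Let $g_\Sigma$ and $f_\Sigma$ be the restrictions of $g$ and $f$ to $\Sigma$, and put $\bar g=g_\Sigma+dz^2$. Then $g-\bar g$ and $f-f_\Sigma$ are smooth and vanish along $z=0$.

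\medskip\noindent\textbf{Step 1: reduction to the form (\ref{pair}).}
Fix a smooth $\chi:[0,\infty)\to[0,1]$ that is $0$ on $[0,1]$ and $1$ on $[2,\infty)$. For small $\rho>0$ set
\[ g_\rho=\bar g+\chi(|z|/\rho)(g-\bar g),\qquad f_\rho=f_\Sigma+\chi(|z|/\rho)(f-f_\Sigma). \]
This pair equals $(g,f)$ for $|z|\ge2\rho$. In this step, constants do not depend on $\rho$. We have $|g_\rho-\bar g|\le C|z|$. The first derivatives of $g_\rho$ and $f_\rho$ are bounded, and their second derivatives are $O(1/\rho)$. Hence $\Ric_{f_\rho}\ge-(C/\rho)g_\rho$ on $\{|z|\le2\rho\}$.

We remove this negative curvature by a conformal change. Let $s=|z|^2+\rho^2$ and
\[ u=\rho\,s^{-1/4}\big(1-\chi(|z|/r_1)\big), \]
where $r_1<r_0/2$ is chosen below. Then $0\le u\le\rho^{1/2}$. On $\{|z|\le r_1\}$, using (\ref{power}) with $p=1/2$, we find
\begin{equation}\label{u}
-\Delta_0u\ge\tfrac14\rho s^{-5/4},\qquad|Du|\le\rho s^{-3/4},\qquad|D^2u|\le C\rho s^{-5/4}.
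\end{equation}
It follows that on this set
\[ |\Delta_{f_\rho}u-\Delta_0u|+|du|^2+|du||df_\rho|\le C\big(r_1+\rho^{1/2}\big)\rho s^{-5/4}. \]

Define $\hat g=e^{2u}g_\rho$ and $\hat f=f_\rho+(n-2)u$. Fix $r_1$ small. Then, for all small $\rho$, formula (\ref{conformal}) gives
\[ \Ric_{\hat f}\ge\Ric_{f_\rho}+\tfrac18\rho s^{-5/4}g_\rho\qquad\mbox{on }\{|z|\le r_1\}. \]
We claim that $\Ric_{\hat f}>\lambda\hat g$ everywhere when $\rho$ is small. On $\{|z|\le2\rho\}$ the added term is at least $c\rho^{-3/2}$, which dominates $C/\rho$. On $\{2\rho\le|z|\le r_1\}$ the added term is positive, $\hat g=(1+O(\rho^{1/2}))g$, and $\Ric_f-\lambda g$ has a fixed positive lower bound. On $\{|z|\ge r_1\}$ the function $u$ is $O(\rho)$ in $C^2$. This proves the claim.

Moreover $\hat g\ge(1-C\rho)g$, and the density of the weighted measure has changed by a factor $1+O(\rho^{1/2})$. On $\{|z|\le\rho\}$ the pair $(\hat g,\hat f)$ has the form (\ref{pair}) with $a=b=u$. On that set (\ref{u}) gives $-\Delta_0u\ge c\rho^{-3/2}$ and $|Du|^2\le1/\rho$.

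Let $C_0$ be the constant of Lemma \ref{warped}, and put $C_1=8C_0$. We now fix $\rho<1$ so small that the claim holds, that properties 2 and 3 hold for $(\hat g,\hat f)$ with $\varepsilon/2$ in place of $\varepsilon$, and that
\begin{equation}\label{margin}
-\Delta_0u-(2d+3)|Du|^2\ge4C_1+2\qquad\mbox{on }\{|z|\le\rho\}.
\end{equation}

\medskip\noindent\textbf{Step 2: stretching.}
For small $t$ and $0<\tau<t$ put
\[ \alpha=\frac t{2R},\qquad\beta=\sqrt{\frac\alpha{8(d+1)}},\qquad\sigma=|z|^2+\tau^2,\qquad w=\Big(\frac{t^2}\sigma\Big)^{(1-\alpha)/2}. \]
We assume $\alpha\le1/2$ and $t\le\rho/4$. Let $V=1+(1-\chi(4|z|/\rho))\,w$ and $\ell=\log V$. On $\{|z|\le\rho\}$ define $(\tilde g,\tilde f)$ by (\ref{pair}) with
\[ a=u+\beta\ell,\qquad b=u+\ell. \]
Elsewhere let $(\tilde g,\tilde f)=(\hat g,\hat f)$. The new pair is smooth. Since $\tilde g\ge\hat g$, property 2 holds.

We check property 1. As $e^{2b}\le8V^2$, it suffices to show that the left sides of both inequalities in (\ref{ab}) exceed $C_1V^2$. On $\{\rho/4\le|z|\le\rho\}$ we have $\ell\to0$ in $C^2$ as $t\to0$, uniformly in $\tau$. So there the inequalities follow from (\ref{margin}).

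On $\{|z|\le\rho/4\}$ we have $V=1+w$. Put $\theta=w/V\in(0,1)$. From (\ref{power}) with $p=1-\alpha$ we obtain
\begin{gather*}
|D\ell|=(1-\alpha)\frac{\theta|z|}\sigma\le\frac\theta{\sqrt\sigma},\\
-\Delta_0\ell-|D\ell|^2=(1-\alpha)\,\theta\,\frac{\alpha|z|^2+3\tau^2}{\sigma^2}\ge\frac{\alpha\theta}{2\sigma}.
\end{gather*}
These two equalities also give $-\Delta_0\ell\ge\theta^2/(4\sigma)$. The function $u$ is smooth and radial, so $|Du|=O(|z|)$. Hence $2|\lp Du,D\ell\rp|\le C_\rho\theta$, where $C_\rho\ge1$ is independent of $t$ and $\tau$. By the choice of $\beta$,
\[ (d+1)|Da|^2\le2(d+1)|Du|^2+\frac{\alpha\theta}{4\sigma}. \]
Combining these estimates with (\ref{margin}) gives
\begin{align}
-\Delta_0b-|Db|^2-(d+1)|Da|^2&\ge4C_1+2+\frac{\alpha\theta}{4\sigma}-C_\rho\theta,\label{first}\\
-\Delta_0a&\ge4C_1+2+\frac{\beta\theta^2}{4\sigma}.\label{second}
\end{align}

Let $w_0=1/C_\rho$. Where $w\le w_0$ we have $V\le2$ and $C_\rho\theta\le1$, so both right sides exceed $C_1V^2$. Where $w\ge w_0$ we have
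\[ \theta\ge\frac{w_0}2,\qquad V\le\frac{2w}{w_0},\qquad\frac1\sigma=\frac{w^{2/(1-\alpha)}}{t^2}\ge\frac{w_0^2w^2}{t^2}. \]
There the terms containing $\sigma$ in (\ref{first}) and (\ref{second}) are at least $c_\rho\min\{\alpha,\beta\}\,t^{-2}V^2$, for some $c_\rho>0$ independent of $t$ and $\tau$. Since $\min\{\alpha,\beta\}\,t^{-2}\to\infty$ as $t\to0$, they exceed $(C_1+C_\rho)V^2$ for small $t$. This proves property 1, for all small $t$ and all $\tau<t$.

The weighted measure of the pair (\ref{pair}) is $e^{2b}e^{-f_\Sigma}\,dvol_\Sigma\,dz$. So Step 2 multiplies the measure by $V^2$. Now $w\le(t/|z|)^{1/2}+t/|z|$, and $|z|^{-2}$ is locally integrable in $\R^3$. Thus $\int(V^2-1)\,dz\to0$ as $t\to0$, uniformly in $\tau$. Fix $t$ so small that properties 1 and 3 hold.

It remains to choose $\tau$. Any curve from $\Sigma$ to $M\setminus U$ crosses the region $\tau\le|z|\le t$, where $e^b\ge w\ge(t/|z|)^{1-\alpha}/\sqrt2$. Its length is therefore at least
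\[ \frac1{\sqrt2}\int_\tau^t\Big(\frac tr\Big)^{1-\alpha}dr=\sqrt2\,R\,\big(1-(\tau/t)^\alpha\big). \]
This exceeds $R$ when $\tau$ is small, which gives property 4. \qed

\section{Failure of Waist Comparison in Codimension Three}\label{failure-sec}

\noindent\textbf{Proof of Theorem \ref{failure}}:
Embed $M$ smoothly in some $\R^m$, with coordinates $x_1,\dots,x_m$. Choose $h>0$ so small that every subset of $M$ with Euclidean diameter at most $(3\sqrt2+2\sqrt m)h$ has $g$-diameter at most $\delta/2$.

Let $L_i=t_i+h\mathbb Z$. By Sard's theorem we can choose $t_1,\dots,t_m$ so that, for each triple $I$ of indices, all points of $\prod_{i\in I}L_i$ are regular values of $(x_i)_{i\in I}$ on $M$. Then
\[ \Sigma_I=\{x\in M:x_i\in L_i\mbox{ for all }i\in I\} \]
is a closed submanifold of codimension three with trivial normal bundle. Let $K$ be the union of the $\Sigma_I$.

\medskip\noindent\textbf{Step 1: pushing $K$ away.}
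Add a constant to $f$ so that $\vol_f(M)=1$. Apply Proposition \ref{stretch} to the finitely many $\Sigma_I$ one after another, with parameters $\varepsilon$ and $2R$. Each application uses the pair produced by the previous one, so it does not matter that the $\Sigma_I$ intersect. Each time, choose the neighborhood $U_I$ to have current weighted volume at most $\varepsilon$.

A single application then changes the weighted measure by at most $3\varepsilon$ in total variation, and multiplies the length of any curve by at least $1-\varepsilon$. Let $U=\bigcup U_I$, and let $\delta'\in(0,1)$. If $\varepsilon$ is small enough, the final pair $(\tilde g,\tilde f)$ has $\Ric_{\tilde f}>\lambda\tilde g$ and satisfies
\begin{gather}
\tilde\mu(U)\le\delta',\qquad\tilde\mu(A)\le\mu(A)+\delta'\ \mbox{ for every Borel set }A,\label{meas}\\
d_{\tilde g}\ge(1-\delta')\,d_g,\qquad d_{\tilde g}(K,M\setminus U)>R.\label{dist}
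\end{gather}
We take $\delta'\le\delta/2$ so small that $R/(1-\delta')<R+\delta/2$.

Let $K_\omega$ be the set of points of $M$ for which at least three coordinates $x_i$ lie within $\omega$ of $L_i$. These compact sets decrease to $K$ as $\omega\to0$. By (\ref{dist}) we can fix $\omega<h/2$ with
\begin{equation}\label{far}
\tilde N_R(K_\omega)\subset U.
\end{equation}

\medskip\noindent\textbf{Step 2: the map.}
Let $\phi_i:\R\to\R$ be the continuous map that sends each component of $\{s:d(s,L_i)\ge\omega\}$ to its midpoint and is affine on the intervals in between. Put $\phi(x)=(\phi_1(x_1),\dots,\phi_m(x_m))$. Then $|\phi(x)-x|\le h\sqrt m$.

If $x\in M\setminus K_\omega$, then $\phi_i(x_i)\in L_i+h/2$ for all but at most two indices $i$. So $\phi(M\setminus K_\omega)$ lies in a finite union $P$ of squares of the cubical grid with vertex set $\prod(L_i+h/2)$. Divide each square into two triangles.

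Let $\Psi:P\to\R^3$ be affine on each triangle and send the vertices to generic points. Four generic affine planes in $\R^3$ have no common point. So no point lies in the images of four pairwise disjoint triangles. Extend $\Psi$ continuously to $\R^m$ and define $F=\Psi\circ\phi$ on $M$.

Fix $y\in\R^3$. Among the triangles whose image contains $y$, take a maximal pairwise disjoint family. It has at most three members, and every triangle whose image contains $y$ meets one of them. Hence $P\cap\Psi^{-1}(y)$ is covered by three sets of diameter at most $3\sqrt2\,h$. By the choice of $h$, the set $F^{-1}(y)\setminus K_\omega$ is covered by three sets of $g$-diameter at most $\delta/2$.

Let $r\le R$. By (\ref{dist}) and (\ref{far}), $\tilde N_r(F^{-1}(y))$ lies in the union of $U$ and three $g$-balls of radius $r+\delta$. Now (\ref{small}) follows from (\ref{meas}). \qed

\noindent\textbf{Proof of Corollary \ref{riem}}:
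Let $M$ be the round $n$-sphere of radius $\sqrt{n-2}$, with $f$ constant. Then $\Ric>g$. Choose $n\ge4$ so large that balls of radius $R+1$ have measure at most $\varepsilon/6$. Apply Theorem \ref{failure} with $\lambda=1$ and $\delta=\min\{1,\varepsilon/2\}$. The $R$-neighborhoods of all fibers of the resulting map then have measure at most $\varepsilon$.

By Lemma \ref{lift}, for every large $q$ there is a metric on $X=S^n\times S^q$ with $\Ric\ge1$ such that the projection to $(S^n,\tilde g)$ is $1$-Lipschitz and pushes normalized volume to $\tilde\mu$. The composition of the projection with the map above has the required property.

For the last statement, consider the model space of dimension $N>k$, the round sphere of radius $\sqrt{N-1}$. The mean square distance to a great subsphere of codimension $k$ is at most $\pi^2k/4$. So the $3\sqrt k$-neighborhood of that subsphere has more than half of the volume. Now take $R=3\sqrt k$ and $\varepsilon=1/2$, and regard $F$ as a map to $\R^k$. \qed

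\noindent\textbf{Proof of Corollary \ref{transport}}:
Start again from the round $n$-sphere of radius $\sqrt{n-2}$. Let $0<r<\min\{1,L\}$, and apply Theorem \ref{failure} with $\lambda=1$, $R=r$ and $\delta=r^n$. We obtain $(\tilde g,\tilde f)$ and $F$ such that the $r$-neighborhood of every fiber has measure at most $C_nr^n$.

Suppose that $T:\R^N\to(S^n,\tilde g)$ is $L$-Lipschitz and pushes $\gamma_N$ to $\tilde\mu$. By adding variables we may assume $N\ge3$. The map $T$ sends the $(r/L)$-neighborhood of a fiber of $F\circ T$ into the $r$-neighborhood of a fiber of $F$. So (\ref{Gromov}), applied to $F\circ T$, gives
\[ c\,(r/L)^3\le\gamma_3(B(0,r/L))\le C_nr^n. \]
Since $n\ge4$, this is false when $r$ is small enough in terms of $n$ and $L$. \qed

\section{Examples and Remarks}\label{examples}

The model spaces show how far Theorem \ref{waist} could be improved.

\begin{Ex}
Let $M\subset\R^{n+1}$ be the round sphere of radius $\sqrt{n-1}$, so that $\Ric=1$, and let $F=(x_1,x_2)$. For fixed $n$, the $r$-neighborhood of every fiber has measure $O(r^2)$ as $r\to0$. As $n\to\infty$, the largest such measure tends to $1-e^{-r^2/2}$.
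\end{Ex}

So the exponent in part a) cannot be less than $2$, and the coefficient of $r$ in part c) cannot be increased. The next example shows that a spectral gap alone does not give a waist inequality for planar maps.

\begin{Ex}\label{expander}
Glue copies of a fixed hyperbolic pair of pants according to a sequence of cubic expander graphs. The resulting closed surfaces have curvature $-1$, area tending to infinity, and $\lambda_1\ge c_0>0$ \cite{Bu}. Collapse each surface onto its graph, and draw the graph in the plane with only double crossings. Every fiber of the composition lies in two sets of uniformly bounded diameter. Hence, for fixed $r$, the normalized measures of the $r$-neighborhoods of the fibers tend to zero uniformly.
\end{Ex}

Here $\Ric\ge-\lambda_1/c_0$. Thus the number $1/500$ in Theorem \ref{waist} cannot be replaced by an arbitrarily large constant.

We close with the two problems that our methods leave open.

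\begin{ques}
Does the sharp waist inequality hold for $k=2$? That is, if $\Ric_f\ge1$, does every continuous map to $\R^2$ have a fiber $Z$ with $\mu(N_r(Z))\ge1-e^{-r^2/2}$? Is part a) of Theorem \ref{waist} at least true with exponent $2$?
\end{ques}

The weighted examples exist from dimension four on, but the Riemannian examples of Corollary \ref{riem} have large dimension.

\begin{ques}
What is the least $n$ for which the sharp waist inequality for maps to $\R^3$ fails on some closed $n$-manifold with $\Ric\ge n-1$?
\end{ques}

\appendix
\section{From the Bakry-Emery tensor to the Ricci tensor}\label{lott}

The following construction is due to Lott \cite{Lo}. We include the short proof in the form used above.

\begin{lemma}\label{lift}
Let $M$ be closed with $\Ric_f>\lambda g$. For every sufficiently large $q$ there is a metric on $M\times S^q$ with $\Ric>\lambda$ such that the projection to $M$ is $1$-Lipschitz and pushes normalized volume to $\mu$.
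\end{lemma}

\Pf Take the warped product $g+\varphi^2g_{S^q}$ with $\varphi=\tau e^{-f/q}$, where $\tau>0$ is a constant. The volume of the fiber is proportional to $e^{-f}$, which gives the statement about the measures.

The Ricci tensor has no mixed terms. On horizontal vectors it equals
\[ \Ric-q\,\frac{\Hess\,\varphi}\varphi=\Ric_f-\frac1q\,df\otimes df. \]
This is greater than $\lambda g$ when $q$ is large. On unit vertical vectors it equals
\[ \frac{q-1}{\varphi^2}-\frac{\Delta\varphi}\varphi-(q-1)\frac{|\nabla\varphi|^2}{\varphi^2}. \]
The last two terms do not depend on $\tau$. So for $q\ge2$ this is greater than $\lambda$ once $\tau$ is small. \qed

\end{document}
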